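# Adapted algebras and rigid modules

Claude

*Autonomous unpublished manuscript*

**ABSTRACT.** *Let $U^-$ be a maximal unipotent subgroup of a complex semisimple group, and let $\mathcal B^*$ be the dual canonical basis of $\mathbb C_q[U^-]$. Caldero called adapted the subalgebras spanned by maximal multiplicative subsets of $\mathcal B^*$, and constructed one for each reduced decomposition of $w_0$. We classify all adapted algebras, in every type. They correspond bijectively to the maximal rigid modules over a preprojective algebra which are stable under a graph automorphism. Each is a $q$-polynomial algebra having a common localization with $\mathbb C_q[U^-]$. In simply laced type, it follows that an element of $\mathcal B^*$ is real if and only if its component of the nilpotent variety has a dense orbit, and that the open orbit conjecture of Geiss, Leclerc and Schröer holds.*

## 0. Introduction.

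**0.1.** Let $\mathfrak g$ be a complex semisimple Lie algebra, $U^-$ a maximal unipotent subgroup of the corresponding group, and $N=\dim U^-$. Let $\mathcal B^*$ be the dual canonical basis of $A=\mathbb C_q[U^-]$. Elements $b,b'$ of $\mathcal B^*$ are said to *$q$-commute* if $bb'\in q^{\mathbb Z}b'b$, and to be *multiplicative* if $bb'\in q^{\mathbb Z}\mathcal B^*$. Berenstein and Zelevinsky, [6], conjectured that the two properties are equivalent. Leclerc, [28], found that $b$ need not be multiplicative with itself. When it is, $b$ is called *real*. We call $b$ *strongly real* if all its powers are in $q^{\mathbb Z}\mathcal B^*$. The two notions agree in simply laced type, [21].

The following notion is due to Caldero, [9, 2.2].

**Definition.** A subalgebra of $A$ is *adapted* if it is spanned by a subset $P^*$ of $\mathcal B^*$ such that

(i) every product of elements of $P^*$ is in $q^{\mathbb Z}\mathcal B^*$,

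(ii) no element of $\mathcal B^*\setminus P^*$ is multiplicative with all elements of $P^*$.

The main theorem of [9] says that the quantum flag minors attached to a reduced decomposition of the longest Weyl group element $w_0$ generate an adapted algebra. Our purpose is to find all adapted algebras.

**0.2.** The Cartan datum of $\mathfrak g$ is obtained by folding a simply laced Dynkin graph $\Delta$ along an automorphism $\gamma$, with $\gamma=1$ if $\mathfrak g$ is simply laced. Let $\Pi$ be the preprojective algebra of $\Delta$. A $\Pi$-module $R$ is *rigid* if $\mathrm{Ext}^1_\Pi(R,R)=0$. Each $b\in\mathcal B^*$ determines an irreducible component $Z_b$ of a variety of $\Pi$-modules, see 1.4. This component has a dense orbit if and only if it contains a rigid module.

**Conjecture.** For $\mathfrak g$ simply laced, $b$ is real if and only if $Z_b$ has a dense orbit.

The "if" part goes back to Geiss and Schröer, [19]. Lapid and Mínguez, [26], stated the equivalence in type A. There it characterizes the irreducible representations $\pi$ of $p$-adic general linear groups for which $\pi\times\pi$ is irreducible. The related *open orbit conjecture*, [16, Conjecture 18.1], predicts that $b$ specializes to a dual semicanonical basis element when $Z_b$ has a dense orbit.

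**0.3.** Let us review what is known. The flag minors form a cluster of $A$, and all quantum cluster monomials belong to $\mathcal B^*$ up to powers of $q$. This is due to Qin, [31], and Kang, Kashiwara, Kim and Oh, [21], in simply laced type, and to Qin, [32], and McNamara, [30], in general. In symmetric type, Kashiwara and Kim, [22], proved the maximality property for clusters.

Recent papers treat elements not known to be cluster monomials. In symmetric type, Sakamoto, [36], shows that a maximal commuting family of real prime elements has $N$ members, has the Laurent property and can be mutated. He also proves that real elements are cluster monomials when the cluster algebra is acyclic. In type A, Droschl, [11], proves the "if" part of Conjecture 0.2, and Lapid and Mínguez, [26], [27], prove the equivalence for multisegments without repeated segments.

**0.4.** Our results are the following. Unless otherwise stated, $\mathfrak g$ is any semisimple Lie algebra.

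1) The adapted algebras are in bijection with the $\gamma$-stable maximal rigid $\Pi$-modules, see Theorems 4.2 and 4.3. Each is a $q$-polynomial algebra in $N$ variables, and $A$ lies in the corresponding quantum torus. Every subset of $\mathcal B^*$ with property (i) lies in an adapted algebra.

2) An element $b$ is strongly real if and only if $Z_b$ has a dense orbit, see Corollary 5.1. Hence Conjecture 0.2 holds in types A, D, E. So does the open orbit conjecture, see Corollary 5.3.

3) The Berenstein-Zelevinsky equivalence holds whenever one of the two elements lies in an adapted algebra, see Corollary 5.2. For simply laced $\mathfrak g$, this is in [21].

4) The parameters of an adapted algebra are the integral points of a unimodular cone, see Corollary 5.4. This answers a question of [9, 4.1].

We do not prove that every adapted algebra comes from a cluster; see 5.5 for what remains open.

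The main tool is a product $S$ of quantum dilogarithms. In section 2, we compute from $S$ the basis elements whose parameter is a large multiple of a given one. It follows that certain factors of $S$ are trivial near the parameter of a strongly real element. In section 3, a positivity argument for exponential sums shows that these factors detect all semistable modules over a Jacobian algebra. A theorem of Asai then produces the rigid module.

## 1. Notations and recollections.

**1.1.** The simple roots of $\mathfrak g$ are indexed by the $\gamma$-orbits $\mathbf i$ of vertices of $\Delta$, with $(\alpha_{\mathbf i},\alpha_{\mathbf i})=2|\mathbf i|$, [29, 14.1]. Choose a $\gamma$-stable bipartition of $\Delta$ into *odd* and *even* vertices. Let $Q$ be the orientation whose sources are the odd vertices. Let $h$ be the Coxeter number of the component under consideration, and set
$$\Omega=\{(i,r):\ i\in\Delta,\ 1\le r\le h,\ r\text{ has the parity of }i\},\qquad \Omega_0=\{(i,r)\in\Omega:\ r\le h-2\}.$$
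The elements with a given $i$ form the *row* $i$. The indecomposable representations of $Q$ are the $M_{i,r}$, $(i,r)\in\Omega$. Here $M_{i,r}$ is the injective at $i$ if $r\le2$, and $M_{i,r+2}=\tau M_{i,r}$.

Let $L\simeq\mathbb Z^N$ be the lattice of $\gamma$-invariant vectors of $\mathbb Z^\Omega$, and $L_+$ its nonnegative part. Listing the $\gamma$-orbits of $\Omega$ by increasing $r$ gives a reduced decomposition of $w_0$. The corresponding Lusztig parametrization identifies $\mathcal B^*$ with $L_+$.

Let $D$ be the set of $\gamma$-invariant vectors of $\mathbb Z_{\ge0}^{\Omega_0}$, and let $|d|$ be the sum of the entries of $d$. Define $g:\mathbb Z^\Omega\to\mathbb Z^{\Omega_0}$ and a pairing by
$$g(\mathbf m)_{i,r}=m_{i,r}-m_{i,r+2},\qquad \langle\mathbf m,d\rangle=g(\mathbf m)\cdot d .$$
Fix $\rho\in L$ with $g(\rho)=(1,\dots,1)$, so that $\langle\rho,d\rangle=|d|$. Let $(u_{i,r})$ be the standard basis of $\mathbb Z^\Omega$. We denote by $d\mapsto\hat d$ the injective linear map $\mathbb Z^{\Omega_0}\to\mathbb Z^\Omega$ which sends the basis vector of index $(i,r)$ to $-u_{i,r}-u_{i,r+2}+\sum_{j\sim i}u_{j,r+1}$.

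Let $\Gamma$ be the quiver with vertex set $\Omega_0$ and arrows
$$\alpha:(i,r)\to(j,r+1)\quad(j\sim i),\qquad t:(i,r+2)\to(i,r).$$
Its potential $W$ is the sum of the triangles $(i,r)\to(j,r+1)\to(i,r+2)\to(i,r)$, with sign $+$ for $i$ odd and $-$ for $i$ even. It is $\gamma$-invariant. The Euler form $\chi(d,e)=\sum_kd_ke_k-\sum_{k\to l}d_ke_l$ of $\Gamma$ satisfies
$$\langle\hat d,e\rangle=\chi(e,d)-\chi(d,e).\tag{1.1.1}$$

For an orbit $\mathbf i$, let $[a,b]_{\mathbf i}$ be the characteristic function of $\{(i,r)\in\Omega:\ i\in\mathbf i,\ a\le r\le b\}$.

**1.2.** We work over $\mathbb K=\mathbb C(q^{1/2})$, and powers of $q$ may now have half-integral exponents. The flag minors have parameters $[1,b]_{\mathbf i}$, which form a basis of $L$. They are the initial cluster of a quantum cluster structure on $A$, [18], [20]. Thus $A$ embeds in a quantum torus $\mathcal T$ with basis $X^{\mathbf m}$, $\mathbf m\in L$, where
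$$X^{\mathbf m}X^{\mathbf n}=q^{\lambda(\mathbf m,\mathbf n)}X^{\mathbf m+\mathbf n},\qquad\lambda(\mathbf m,\hat d)=\langle\mathbf m,d\rangle ,$$
and $\lambda$ is skew-symmetric. Some authors use $q^{-1}$ in place of $q$; this affects none of the notions of 0.1. Setting $Y^d=X^{\hat d}$, we have
$$X^{\mathbf m}Y^dX^{-\mathbf m}=q^{2\langle\mathbf m,d\rangle}Y^d.\tag{1.2.1}$$
The bar involution is the $\mathbb C$-linear antiautomorphism which inverts $q^{1/2}$ and fixes each $X^{\mathbf m}$.

Qin's theorem, [32], says that after normalization and inversion of the frozen variables, $\mathcal B^*$ is the common triangular basis. We use the following part of it.

**Theorem.** *The localization of $A$ at the frozen variables has a basis $B(\mathbf m)$, $\mathbf m\in L$, of bar-invariant elements such that:*

*(i) $B(\mathbf m)\in X^{\mathbf m}+\sum_{d\in D\setminus0}\mathbb Z[q^{\pm1/2}]X^{\mathbf m+\hat d}$. For $\mathbf m\in L_+$, it is the element of $\mathcal B^*$ with parameter $\mathbf m$, up to a power of $q$.*

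*(ii) If $g(\mathbf n)\ge0$, then*
$$q^{-\lambda(\mathbf n,\mathbf m)}X^{\mathbf n}B(\mathbf m)\in B(\mathbf m+\mathbf n)+\sum_{d\in D\setminus 0}q^{1/2}\mathbb Z[q^{1/2}]\,B(\mathbf m+\mathbf n+\hat d).$$

*(iii) The basis contains the quantum cluster monomials, with arbitrary integral exponents on the frozen variables.* ◇

We identify $\mathcal B^*$ with $\{B(\mathbf m):\mathbf m\in L_+\}$. Two basis elements $q$-commute if and only if their product is bar-invariant up to a power of $q$. In particular, multiplicative elements $q$-commute. By (i), their parameters add under multiplication.

**1.3.** Let $\mathbb K[[Y]]$ be the ring of series $f=\sum_{d\in D}f_dY^d$. We write $\mathrm{supp}\,f$ for the set of *nonzero* $d$ with $f_d\neq0$. We compute in the ring of finite sums of elements $X^{\mathbf m}f$. Two elements of $X^{\mathbf m}\mathbb K[[Y]]$ are related by $\equiv_k$ if their terms with $|d|\le k$ agree.

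The quantum dilogarithm is
$$\mathbb E_v(y)=\sum_{n\ge0}\frac{v^{n^2}y^n}{(1-v^2)\cdots(1-v^{2n})}=\exp\sum_{n\ge1}\frac{(-y)^n}{n(v^n-v^{-n})}.$$
It satisfies $\mathbb E_v(y)=(1+vy)\mathbb E_v(v^2y)$. Consider the vectors $[a,b]_{\mathbf i}\in D$, where $1\le a\le b\le h-2$ and $a,b$ have the parity of $\mathbf i$. List them as $c_1,\dots,c_s$, by increasing $a$, then by orbit, then by increasing $b$. For $c_k=[a,b]_{\mathbf i}$, put $\mathbb E_k=\mathbb E_v(Y^{c_k})$ with $v=q^{|\mathbf i|}$, and set
$$S=\mathbb E_1^{-1}\cdots\mathbb E_s^{-1}.$$
The next lemma is an instance of the description of mutations by dilogarithms, see [24].

**Lemma.** *We have $B(\mathbf m)=SX^{\mathbf m}S^{-1}$ if $g(\mathbf m)\le0$, and $S^{-1}B(\mathbf m)S\in\mathcal T$ for all $\mathbf m\in L$.*

*Proof.* We use the mutation sequence given by the T-systems, [16, §13], [18], [32]. It has one step for each $c_k=[a,b]_{\mathbf i}$, in the order above. This step replaces $B([a,b]_{\mathbf i})$ by $B([a+2,b+2]_{\mathbf i})$. Its exchange monomials have parameters $\mathbf p=[a,b+2]_{\mathbf i}+[a+2,b]_{\mathbf i}$ and $\mathbf p+\hat c_k$.

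Let $S_k=\mathbb E_1^{-1}\cdots\mathbb E_k^{-1}$. We show by induction that after $k$ steps each variable $B(\mathbf n)$ of the cluster equals $S_kX^{\mathbf n}S_k^{-1}$. We have $\langle\mathbf n,c_k\rangle=\sum_{i\in\mathbf i}(n_{i,a}-n_{i,b+2})$. The variables unchanged at step $k$ belong to other rows, or have one of the parameters
$$[a+2,b']_{\mathbf i}\ (b'\le b),\qquad [a,b']_{\mathbf i}\ (b'\ge b+2),\qquad [a',h]_{\mathbf i}\ (a'<a).$$
For these the pairing vanishes, so $X^{\mathbf n}$ commutes with $\mathbb E_k$. For the new parameter $\mathbf n$ the pairing is $-|\mathbf i|$, so
$$\mathbb E_k^{-1}X^{\mathbf n}\mathbb E_k=X^{\mathbf n}(1+vY^{c_k})=X^{\mathbf n}+X^{\mathbf n+\hat c_k}.$$
By the exchange relation, the conjugate of this element by $S_{k-1}$ is the new variable.

The last cluster has parameters $[a,h]_{\mathbf i}$. Its cluster monomials are therefore the $B(\mathbf m)$ with $g(\mathbf m)\le0$, which proves the first assertion. The second is the Laurent phenomenon for this cluster. ◇

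**1.4.** Let $\Pi$ be the preprojective algebra of $Q$ over $\mathbb C$. It is finite dimensional and selfinjective. For a $\Pi$-module $R$, let $\mathbf m(R)\in\mathbb Z^\Omega_{\ge0}$ record the multiplicities of the $M_{i,r}$ in its restriction to $Q$.

Let $E$ be the space of representations of $Q$ of a given dimension vector. The $\Pi$-modules of this dimension vector form a subvariety $\Lambda\subset T^*E$, the union of the conormal bundles of the orbits $O_{\mathbf m}$. The closures $Z_{\mathbf m}$ of these bundles are the irreducible components of $\Lambda$. For $b=B(\mathbf m)$ we put $Z_b=Z_{\mathbf m}$; this does not depend on the orientation, [4]. A module is rigid if and only if its orbit is open in $\Lambda$, [14]. So a rigid module $R$ is determined by $\mathbf m(R)$.

Maximal rigid modules are taken basic and up to isomorphism. They give the cluster-tilting objects of the stable category, which is 2-Calabi-Yau, [14]. One of them is $V=\bigoplus_\Omega V_{i,r}$, where $V_{i,r}=\Pi\otimes_{\mathbb CQ}M_{i,r}$, [15]. Its nonprojective summands are indexed by $\Omega_0$. Its stable endomorphism algebra $J$ is the Jacobian algebra of $(\Gamma,W)$, [8]. Thus $J$-modules, such as $\underline{\mathrm{Hom}}(V,R)$, are representations of $\Gamma$ and critical points of $\mathrm{tr}\,W$.

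Every $R$ has a resolution $0\to V''\to V'\to R\to0$ with $V',V''\in\mathrm{add}\,V$, on which $\mathrm{Hom}_\Pi(V,-)$ is exact. By adjunction, it splits over $Q$. Since $\mathbf m(V_{i,r})=u_{i,r}+u_{i,r-2}+\cdots$, the index $[V']-[V'']$ of $R$ in the stable category is $g(\mathbf m(R))$.

For a maximal rigid module $T=\bigoplus T_j$, let $K_T\subset\mathbb Q^{\Omega_0}$ be the cone spanned by the $g(\mathbf m(T_j))$. For $\omega\in\mathbb Q^{\Omega_0}$, a representation $M$ of $\Gamma$ is *$\omega$-semistable* if $\omega\cdot\underline{\dim}\,M=0$ and $\omega\cdot\underline{\dim}\,U\le0$ for all $U\subset M$. Maximal rigid modules correspond to two-term silting complexes over $J$, [1, Theorem 4.7]. Through this correspondence, [1, Theorems 2.10 and 5.1] and [3, §3, Theorem 3.17] read as follows.

**Theorem.** *(i) The $g(\mathbf m(T_j))$, for $T_j$ nonprojective, form a basis of $\mathbb Z^{\Omega_0}$. The cones of distinct maximal rigid modules have disjoint interiors.*

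*(ii) A vector $\omega\in\mathbb Q^{\Omega_0}$ is interior to some $K_T$ if and only if there is no nonzero $\omega$-semistable $J$-module.*

*(iii) Every rigid module lies in $\mathrm{add}\,T$ for a canonical maximal rigid module $T$, its Bongartz completion with respect to $V$.* ◇

In particular, each boundary point of $K_T$ admits a nonzero semistable $J$-module. As $V$ is $\gamma$-stable, the Bongartz completion of a $\gamma$-stable module is $\gamma$-stable. For $T$ maximal rigid and $\gamma$-stable, set
$$C_T=L\cap\{\mathbf m(R):\ R\in\mathrm{add}\,T\}.$$

**Lemma.** *The monoid $C_T$ is generated by a basis of $L$, and $C_T=\{\mathbf m\in L_+:\ g(\mathbf m)\in K_T\}$.*

*Proof.* The parameters of the indecomposable projectives form a basis of $\ker g$. So the $\mathbf m(T_j)$ form a basis of $\mathbb Z^\Omega$, permuted by $\gamma$. Their orbit sums form a basis of $L$ and generate $C_T$.

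Let $\mathbf m\in L_+$ with $g(\mathbf m)\in K_T$. Then $\mathbf m+\mathbf m(P)=\mathbf m(R)$ for some projective $P$ and some $R\in\mathrm{add}\,T$. Since $P$ is projective, the modules in which $P$ embeds form an open subset of $\Lambda$. It meets $Z_{\mathbf m(R)}$, as it contains $M\oplus P$ for $M\in O_{\mathbf m}$. So it contains $R$. Since $P$ is injective, it is a summand of $R$, and $\mathbf m\in C_T$. ◇

**1.5.** Let $\widetilde B(\mathbf m)$, $\mathbf m\in\mathbb Z_{\ge0}^\Omega$, be the basis of 1.2 for the simply laced algebra of type $\Delta$. Fix $\mathbf m,\mathbf m'\in L_+$ and write
$$\widetilde B(\mathbf m)\widetilde B(\mathbf m')=\sum\tilde c^{\,\mathbf n}_j\,q^j\widetilde B(\mathbf n),\qquad B(\mathbf m)B(\mathbf m')=\sum c^{\mathbf n}_j\,q^jB(\mathbf n).$$
Let $IC_{\mathbf n}$ be the simple perverse sheaf attached to $O_{\mathbf n}\subset E$. Split the underlying graded space according to the dimension vectors of $\mathbf m$ and $\mathbf m'$. Scaling one summand defines an action of $\mathbb C^*$ on $E$. Lusztig's functor Res is the hyperbolic restriction to the fixed subspace $E^0$: one restricts to the attracting set and pushes forward with compact supports.

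The geometric construction of the canonical basis, [29, Chapters 9, 12, 14], gives the following; see [35] for the identification of the parameters.

**Theorem.** *(i) The integer $\tilde c^{\,\mathbf n}_j$ is the multiplicity of $IC_{\mathbf m}\boxtimes IC_{\mathbf m'}[j+j_0]$ in the semisimple complex $\mathrm{Res}\,IC_{\mathbf n}$, where $j_0$ depends only on the dimension vectors.*

*(ii) For $\mathbf n\in L_+$, the integer $c^{\mathbf n}_j$ is the trace of an operator of finite order on a space of dimension $\tilde c^{\,\mathbf n}_j$.* ◇

## 2. Large multiples in the dual canonical basis.

**2.1.** Let $\mathfrak l$ be the set of $x\in\mathbb K[[Y]]$ without constant term such that $\bar x=-x$ and every $[x,X^{\mathbf m}]$ has coefficients in $\mathbb C[q^{\pm1/2}]$. It is a Lie algebra, and it is the product of its homogeneous components. Let $\mathcal G=\exp\mathfrak l$. Conjugation by $\mathcal G$ commutes with the bar involution and preserves the series with coefficients in $\mathbb C[q^{\pm1/2}]$. Since $|\mathbf i|$ divides $\langle\mathbf m,[a,b]_{\mathbf i}\rangle$, the exponential formula of 1.3 shows that $S\in\mathcal G$.

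For $\mathbf m\in\mathbb QL$, induction on $|d|$ gives a unique factorization
$$S=S^{\mathbf m}_-\,S^{\mathbf m}_0\,S^{\mathbf m}_+$$
into series with constant term 1, on whose supports $\langle\mathbf m,\cdot\rangle$ is respectively negative, zero and positive. The same induction can be carried out in $\mathcal G$, so the factors belong to $\mathcal G$. This is the factorization familiar from wall-crossing theory, [25].

**2.2.** Let $\mathfrak o\subset\mathbb K$ be the set of functions vanishing at $q^{1/2}=0$. The following condition was proposed by Ambrosino and Gaiotto, [2], [13], to characterize canonical bases in gauge theory. We deduce it from triangularity.

**Proposition.** *For $\mathbf m\in L$ and $d\ne0$, the coefficient of $X^{\mathbf m+\hat d}$ in $B(\mathbf m)S$ lies in $\mathfrak o$.*

*Proof.* We argue by induction on $|d|$, for all $\mathbf m$ at once. For $n$ large, apply Theorem 1.2 (ii) to $X^{\mathbf m+n\rho}B(-n\rho)$ and multiply on the right by $S$. By Lemma 1.3, $B(-n\rho)S=SX^{-n\rho}$. Writing $S=\sum s_eY^e$ and using (1.2.1), we obtain
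$$X^{\mathbf m}\sum_eq^{2n|e|}s_eY^e=B(\mathbf m)S+\sum_{e\ne0}a_e\,B(\mathbf m+\hat e)S,\qquad a_e\in\mathfrak o.$$
Consider the coefficient of $X^{\mathbf m+\hat d}$. On the left it lies in $\mathfrak o$ if $n$ is large enough. In the last sum it lies in $\mathfrak o$ by induction. ◇

**2.3. Proposition.** *Let $\mathbf m\in L$. There is a series $H$ with constant term 1, supported on $\langle\mathbf m,\cdot\rangle=0$, such that for each $k$ and all sufficiently large $n$,*
$$B(n\mathbf m)\equiv_k S^{\mathbf m}_-\,X^{n\mathbf m}H\,(S^{\mathbf m}_-)^{-1}.$$

*Proof.* We omit the superscript $\mathbf m$. Each element of $\mathbb K$ is congruent modulo $\mathfrak o$ to a unique bar-invariant Laurent polynomial. By induction on $|d|$, we can therefore choose $H$ as in the statement, with bar-invariant Laurent coefficients, so that the nonconstant coefficients of $HS_0$ lie in $\mathfrak o$.

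The element $F_n=S_-X^{n\mathbf m}HS_-^{-1}$ has bar-invariant Laurent coefficients, by 2.1. Moreover $F_nS=S_-X^{n\mathbf m}(HS_0)S_+$. Take terms $Y^a,Y^b,Y^c$ of $S_-$, $HS_0$, $S_+$. Then
$$Y^aX^{n\mathbf m}Y^bY^c=q^{\,n(\langle\mathbf m,c\rangle-\langle\mathbf m,a\rangle)+\kappa}\,X^{n\mathbf m+\hat a+\hat b+\hat c},$$
where $\kappa$ does not depend on $n$. The exponent tends to $+\infty$ unless $a=c=0$, and in that case it is zero. So for $n$ large, the coefficients of $F_nS$ with $0<|d|\le k$ lie in $\mathfrak o$.

Suppose that $F_n-B(n\mathbf m)$ has a nonzero coefficient with $|d|\le k$, and take $|d|$ minimal. It is also a coefficient of $(F_n-B(n\mathbf m))S$. By Proposition 2.2, it is a bar-invariant Laurent polynomial lying in $\mathfrak o$. So it is zero, a contradiction. ◇

**2.4. Proposition.** *If $B(\mathbf m)$ is strongly real, then $S_0^{\mathbf m+\eta\rho}=1$ for all sufficiently small rational $\eta>0$.*

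*Proof.* Put $\theta=S_-^{\mathbf m}$, $\psi=S_0^{\mathbf m}S_+^{\mathbf m}$ and $z=B(\mathbf m)$. For every $n$ we have $z=B((n+1)\mathbf m)B(n\mathbf m)^{-1}$. So Proposition 2.3 gives
$$z=\theta X^{\mathbf m}\theta^{-1}.$$
Hence $z=X^{\mathbf m}f$, where $f$ has constant term 1 and $\langle\mathbf m,\cdot\rangle<0$ on $\mathrm{supp}\,f$. This support is finite, because $z\in\mathcal T$. Let $\Sigma$ be the monoid it generates. We claim that $\mathrm{supp}\,\theta\subset\Sigma$.

Consider
$$x=\theta^{-1}X^\rho\theta=\psi\,(S^{-1}X^\rho S)\,\psi^{-1}.$$
By the first expression, $x$ is the sum of $X^\rho$ and of terms in $X^\rho Y^d$ with $\langle\mathbf m,d\rangle<0$. Since $X^\rho=B(\rho)$, Lemma 1.3 and the second expression show that these integers $\langle\mathbf m,d\rangle$ are bounded below. Thus $x$ is a finite sum of eigenvectors of $\mathrm{Ad}\,X^{\mathbf m}$ with distinct eigenvalues, one of which is $X^\rho$. There is therefore a polynomial $p$ over $\mathbb K$ with $p(\mathrm{Ad}\,X^{\mathbf m})x=X^\rho$. Conjugating by $\theta$ gives
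$$\theta X^\rho\theta^{-1}=p(\mathrm{Ad}\,z)X^\rho=uX^\rho,$$
where $u$ has constant term 1 and is supported in $\Sigma$. Hence $\theta=u\cdot X^\rho\theta X^{-\rho}$. If $d\in\mathrm{supp}\,\theta\setminus\Sigma$ has minimal $|d|$, this equation gives $\theta_d=q^{2|d|}\theta_d$, which is impossible. The claim follows.

As $\Sigma$ is finitely generated, $\langle\mathbf m+\eta\rho,\cdot\rangle$ is negative on $\mathrm{supp}\,\theta$ for small $\eta>0$. It is positive on $\mathrm{supp}\,\psi$. We conclude by uniqueness of the factorization. ◇

**2.5.** We next show that, for a family of full rank, $q$-commutation implies multiplicativity.

**Proposition.** *Let $C\subset L$ be a submonoid which spans $\mathbb QL$. Suppose that the $B(\mathbf m)$, $\mathbf m\in C$, pairwise $q$-commute. Then there is a factorization $S=\theta\psi$ in $\mathcal G$ such that:*

*(i) for $\mathbf m\in C$, the form $\langle\mathbf m,\cdot\rangle$ is $\le0$ on $\mathrm{supp}\,\theta$ and $\ge0$ on $\mathrm{supp}\,\psi$,*

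*(ii) if $B(\mathbf n)$ $q$-commutes with all $B(\mathbf m)$, $\mathbf m\in C$, then $B(\mathbf n)=\theta X^{\mathbf n}\theta^{-1}$,*

*(iii) $A\subset\theta\mathcal T\theta^{-1}$.*

*Proof.* Call $\mathbf p\in C$ *$k$-generic* if $\langle\mathbf p,d\rangle\ne0$ whenever $0<|d|\le k$. Such points exist because $C$ is Zariski dense. For such a $\mathbf p$ and $n$ large, Proposition 2.3 gives $(S_-^{\mathbf p})^{-1}B(n\mathbf p)S_-^{\mathbf p}\equiv_kX^{n\mathbf p}$.

Let $\mathbf n$ be as in (ii), and put $x=(S_-^{\mathbf p})^{-1}B(\mathbf n)S_-^{\mathbf p}$. Then
$$X^{n\mathbf p}x\equiv_kq^{2n\lambda(\mathbf p,\mathbf n)}xX^{n\mathbf p},$$
the exponent being determined by the leading terms. By (1.2.1) and genericity, $x\equiv_kX^{\mathbf n}$. That is,
$$B(\mathbf n)\equiv_kS_-^{\mathbf p}X^{\mathbf n}(S_-^{\mathbf p})^{-1}.\tag{2.5.1}$$

Let $\mathbf p'$ be another $k$-generic point. Apply (2.5.1) to $\mathbf n=\mathbf p$, once with $\mathbf p$ and once with $\mathbf p'$. We find that $(S_-^{\mathbf p})^{-1}S_-^{\mathbf p'}$ commutes with $X^{\mathbf p}$ up to order $k$, so it is $\equiv_k1$. Hence there is $\theta\in\mathcal G$ with $\theta\equiv_kS_-^{\mathbf p}$ for all $k$ and all $k$-generic $\mathbf p$. Then $\psi=\theta^{-1}S$ satisfies $\psi\equiv_kS_+^{\mathbf p}$, and (2.5.1) gives (ii).

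If $\mathbf m\in C$ and $\mathbf p$ is $k$-generic, then $n\mathbf m+\mathbf p$ is $k$-generic for $n$ large. Letting $n\to\infty$ gives (i).

Finally, for any $\mathbf n\in L$, consider the terms $X^{\mathbf n+\hat d}$ of
$$\theta^{-1}B(\mathbf n)\theta=\psi\,(S^{-1}B(\mathbf n)S)\,\psi^{-1}.$$
For each $\mathbf m\in C$, (i) and Lemma 1.3 show that $\langle\mathbf m,d\rangle$ is bounded above and below on these terms. Since $C$ spans $\mathbb QL$, there are finitely many such $d$. This proves (iii). ◇

## 3. Semistable modules and exponential sums.

**3.1.** We use Reineke's integration map, [33], twisted by the potential as in [25]. Fix a prime power $\ell$ and a nontrivial additive character $\varepsilon$ of $\mathbb F_\ell$. Specialize $q$ to $\ell^{-1/2}$. This makes sense for $S$ and its factors, whose coefficients have poles only at zero and at roots of unity.

Let $\mathcal A$ be the category of finite dimensional representations $M$ of $\Gamma$ over $\overline{\mathbb F}_\ell$, equipped with a bijective $\ell$-semilinear map $\mathsf F$ which permutes the vertex spaces and the arrows as $\gamma$ does. Its dimension vectors lie in $D$. The function $w(M)=\mathrm{tr}\,W$ takes values in $\mathbb F_\ell$ and is additive on exact sequences. Taking $\mathsf F$-fixed points in the standard two-term complex gives
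$$|\mathrm{Ext}^1(U',U)|\,/\,|\mathrm{Hom}(U',U)|=\ell^{-\chi(e,d)},\qquad d=\underline{\dim}\,U,\quad e=\underline{\dim}\,U'.$$

For functions on the isomorphism classes of $\mathcal A$, set $(f*f')(M)=\sum_{U\subset M}f(U)f'(M/U)$ and
$$I(f)=\sum_{[M]}\frac{f(M)\,\varepsilon(w(M))}{|\mathrm{Aut}\,M|}\,\ell^{\chi(d,d)/2}\,Y^d,\qquad d=\underline{\dim}\,M.$$
By (1.1.1), $Y^dY^e=\ell^{(\chi(d,e)-\chi(e,d))/2}Y^{d+e}$. Riedtmann's formula then gives
$$I(f*f')=I(f)I(f').$$

**3.2. Proposition.** *For the constant function 1, we have $I(1)=S^{-1}$.*

*Proof.* Let $\mathcal A^t$ be the category obtained by keeping only the arrows $t$. Its indecomposable objects are $U_1,\dots,U_s$, where $U_k$ is the sum of a $\gamma$-orbit of interval modules and has dimension vector $c_k=[a,b]_{\mathbf i}$. The endomorphism ring of $U_k$ is the field with $\ell^{|\mathbf i|}$ elements.

For $U\in\mathcal A^t$, let $1_U$ be the characteristic function of the objects of $\mathcal A$ restricting to $U$. Then $I(1_U)$ is the product of $\ell^{\chi(d,d)/2}|\mathrm{Aut}\,U|^{-1}Y^d$ and the sum of $\varepsilon(w)$ over all choices of the maps $\alpha$. On $U_k^n$ these maps are zero, and $\chi(c_k,c_k)=|\mathbf i|$. Hence
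$$\sum_nI(1_{U_k^n})=\sum_n\frac{\ell^{|\mathbf i|n^2/2}}{|GL_n(\mathbb F_{\ell^{|\mathbf i|}})|}Y^{nc_k}=\mathbb E_k .$$
Since $S^{-1}=\mathbb E_s\cdots\mathbb E_1$, it suffices to prove that
$$I(1_{U\oplus U'})=I(1_U*1_{U'})\tag{3.2.1}$$
when $U=U_k^n$ and $U'$ is a sum of objects $U_{k'}$ with $k'<k$.

A nonzero map from an interval $[a,b]$ to an interval $[a',b']$, commuting with $t$ and raising $r$ by $\delta$, exists only if $a+\delta\le a'\le b+\delta\le b'$. A nonsplit extension with submodule $[a,b]$ and quotient $[a',b']$ exists only if $a<a'$. So our ordering gives:

(a) $\mathrm{Hom}(U,U')=0$ and $\mathrm{Ext}^1(U',U)=0$ in $\mathcal A^t$,

(b) no nonzero map from a row of $U$ to a row of $U'$ raises $r$ by 1 and commutes with $t$.

Write the maps $\alpha$ on $U\oplus U'$ in blocks, with off-diagonal parts $x:U\to U'$ and $y:U'\to U$. By (a), $1_U*1_{U'}$ is the characteristic function of the objects which restrict to $U\oplus U'$ and have $x=0$. The part of $w$ involving $x$ or $y$ is
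$$\sum_{i\sim j}\pm\,\mathrm{tr}\big(y_{ij}(x_{ji}t-tx_{ji})\big),$$
where the sum is over ordered pairs and $x_{ji}$ goes from row $i$ to row $j$. If $x\ne0$, this is a nonzero linear form in $y$, by (b). The sum of $\varepsilon(w)$ over $y$ is then zero. This proves (3.2.1). ◇

**3.3.** The following theorem passes from the series $S$ back to modules. A torus action for which the potential has weight one is used in a similar way in [5].

**Theorem.** *Let $\mathbf m\in\mathbb QL$. If there is a nonzero $g(\mathbf m)$-semistable $J$-module, then $S_0^{\mathbf m}\ne1$.*

*Proof.* We may assume $\mathbf m\in L$. Put $\omega=g(\mathbf m)$ and suppose that $S_0^{\mathbf m}=1$.

In each dimension vector, the semistable critical points of $\mathrm{tr}\,W$ form a scheme of finite type over $\mathbb Z$. By hypothesis it has a complex point for some nonzero dimension vector. So it has a point over some finite field $\mathbb F_\ell$. Take the direct sum of its translates by the powers of $\gamma$, and let $\mathsf F$ be Frobenius composed with the cyclic shift. We get a nonzero semistable critical object $M_0$ of $\mathcal A$. Let $d$ be its dimension vector and $n=|d|$.

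Every representation $M$ has a unique filtration $M'\subset M''\subset M$ such that $\omega$ is positive on the nonzero quotients of $M'$, $M''/M'$ is semistable, and $\omega$ is negative on the nonzero subrepresentations of $M/M''$. For $M\in\mathcal A$ it is $\mathsf F$-stable. So $I(1)$ is a product of three series, on whose supports $\omega$ is positive, zero and negative. Let $1_{ss}$ be the characteristic function of the semistable objects. Proposition 3.2 and uniqueness of the factorization give
$$I(1_{ss})=(S_0^{\mathbf m})^{-1}=1 .$$

A *framing* of $M$ is a family of linear maps $\overline{\mathbb F}_\ell^{\,n}\to M_k$, $k\in\Omega_0$. For $M$ semistable, the subrepresentations on which $\omega$ vanishes are closed under intersection. Call a framing *generating* if the smallest of them containing its image is $M$. Let $f(M)$ be the number of generating framings compatible with $\mathsf F$, with $f(M)=0$ if $M$ is not semistable. Then
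$$(f*1_{ss})(M)=\ell^{\,n\dim M}\,1_{ss}(M).$$
Since $I(1_{ss})=1$, it follows that $I(f)=1$.

As in [12], semistable representations of dimension vector $d$ with a generating framing have a smooth moduli space $\mathcal M$, projective over the affine quotient of the representation space. Indeed, they are the stable representations of the framed quiver for the weight equal to $(n+1)\omega_k-1$ at $k\in\Omega_0$ and to $n$ at the framing vertex. For this weight, semistability implies stability. The twisted Frobenius defines $\mathcal M$ over $\mathbb F_\ell$. The base change group acts freely on the stable locus. So by Lang's theorem, the vanishing of the coefficient of $Y^d$ in $I(f)$ means that
$$\sum_{x\in\mathcal M(\mathbb F_\ell)}\varepsilon(w(x))=0.\tag{3.3.1}$$

Now let $\mathbb G_m$ act by scaling the arrows $t$. This action is defined over $\mathbb F_\ell$, and $w$ has weight one. Limits at zero exist in the affine quotient, hence in $\mathcal M$ by properness. We split the sum (3.3.1) according to the limit $x_0$ of $x$, which is a rational fixed point.

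By [7], the points with limit $x_0$ form an affine space. Its coordinate ring over $\mathbb F_\ell$ is a polynomial ring on generators of positive weights. Having weight one, $w$ is a linear form in these generators. The contribution of $x_0$ is therefore zero or a power of $\ell$, and it is a power of $\ell$ if $dw$ vanishes at $x_0$.

The object $M_0$, with a surjective framing, gives a rational critical point of $w$ on $\mathcal M$. The critical locus is closed and $\mathbb G_m$-stable, so the limit of this point is critical too. Hence the sum (3.3.1) is strictly positive, a contradiction. ◇

## 4. Classification of adapted algebras.

**4.1.** For type A, the following vanishing cycle computation is close to [11, Lemmas 3.1 and 4.1].

**Proposition.** *Let $R\oplus R'$ be rigid, with $\mathbf m=\mathbf m(R)$ and $\mathbf m'=\mathbf m(R')$ in $L$. Then $B(\mathbf m)$ and $B(\mathbf m')$ $q$-commute.*

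*Proof.* We use the notation of 1.5, the splitting being that of $R\oplus R'$. This module is a $\mathbb C^*$-fixed point $(x,\xi)$ of $\Lambda\subset T^*E$. Let $O$ be the orbit of $x$. The weights of $\mathbb C^*$ on $E$ are among $0,\pm1$. Choose a representation $E'$ of $\mathbb C^*$, with weights $\pm1$, such that the weights $1$ and $-1$ have the same multiplicity in $T_xO\oplus E'$. We identify $x$ with $(x,0)\in E\times E'$.

On $E\times E'$, consider the invariant function $f(y)=\xi(y-x)+\kappa(y-x)$, where $\kappa$ is an invariant quadratic form. Its restriction to $O\times E'$ is critical at $x$. Every invariant quadratic form on $T_xO\oplus E'$ extends to $E\oplus E'$, so we can choose $\kappa$ to make this critical point nondegenerate. Let $f^0$ be the restriction of $f$ to $E^0$. The weight zero part of $T_xO$ is the tangent space of $O_{\mathbf m}\times O_{\mathbf m'}$. So $x$ is also a nondegenerate critical point of $f^0$ on that orbit. Writing $\phi$ for the perverse vanishing cycle functor, we get
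$$\phi_{f^0}(IC_{\mathbf m}\boxtimes IC_{\mathbf m'})_x\simeq\mathbb C,\quad\text{in degree }0.\tag{4.1.1}$$

Let $\mathcal P=IC_{\mathbf n}\boxtimes\mathbb C_{E'}[\dim E']$. Its singular support lies in the product of $\Lambda$ and the zero section. By rigidity, this product coincides near $(x,\xi)$ with the conormal bundle of $O\times E'$. At a point $y$ of the support of $\phi_f\mathcal P$, the covector $df_y$ lies in the singular support, [23, §8.6]. So this support contains no point near $x$ other than $x$.

Thus the perverse sheaf $\phi_f\mathcal P$ is the sum of a skyscraper at $x$ in degree zero and of a sheaf supported on a closed invariant set not containing $x$. That set does not meet the attracting set of $x$. Hence $(\mathrm{Res}\,\phi_f\mathcal P)_x$ is concentrated in degree zero.

Hyperbolic restriction commutes with the vanishing cycles of an invariant function, [34], [10]. Moreover, $\mathrm{Res}\,\mathcal P$ is a shift of $\mathrm{Res}\,IC_{\mathbf n}$, by an amount independent of $\mathbf n$. So $\phi_{f^0}(\mathrm{Res}\,IC_{\mathbf n})_x$ lies in a single degree, independent of $\mathbf n$. By (4.1.1) and Theorem 1.5 (i), the $\tilde c_j^{\,\mathbf n}$ vanish except for one value of $j$. By Theorem 1.5 (ii), so do the $c_j^{\mathbf n}$. Hence $q^{-j}B(\mathbf m)B(\mathbf m')$ is bar-invariant. ◇

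**4.2.** Let $T$ be a $\gamma$-stable maximal rigid module. Let $A_T$ be the span of the $B(\mathbf m)$, $\mathbf m\in C_T$. By Lemma 1.4 and Proposition 4.1, Proposition 2.5 applies to $C_T$. Let $S=\theta\psi$ be the resulting factorization. We shall use the fact that a divisor of a monomial in a quantum torus is a scalar multiple of a monomial.

**Lemma.** *For $\mathbf n\in L_+$, we have $B(\mathbf n)=\theta X^{\mathbf n}\theta^{-1}$ if and only if $\mathbf n\in C_T$.*

*Proof.* The "if" part is Proposition 2.5 (ii). Suppose that the equality holds and that $\mathbf n\notin C_T$. By Lemma 1.4, $g(\mathbf n)\notin K_T$.

Let $\mathbf p=\mathbf m(T)$. It is the sum of the basis vectors generating $C_T$. So by Proposition 2.5 (i), $\langle\mathbf p,\cdot\rangle$ is negative on $\mathrm{supp}\,\theta$ and positive on $\mathrm{supp}\,\psi$. Since $g(\mathbf p)$ is interior to $K_T$, there are integers $a,b>0$ such that $\mathbf r=a\mathbf p+b\mathbf n$ is sent by $g$ to the boundary of $K_T$. Then $\mathbf r\in C_T$ by Lemma 1.4, and $S_0^{\mathbf r}\ne1$ by Theorems 1.4 and 3.3.

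Let $\theta^0,\psi^0$ be obtained from $\theta,\psi$ by keeping the terms with $\langle\mathbf r,d\rangle=0$. This truncation is multiplicative on the series supported in either closed half-space defined by $\mathbf r$. The factorization of $S$ attached to $\mathbf r$ is therefore
$$S=\big(\theta(\theta^0)^{-1}\big)\,\big(\theta^0\psi^0\big)\,\big((\psi^0)^{-1}\psi\big),$$
and so $\theta^0\psi^0\ne1$.

The elements $y=\theta^0X^{\mathbf p}(\theta^0)^{-1}$ and $y'=\theta^0X^{\mathbf n}(\theta^0)^{-1}$ are truncations of $B(\mathbf p)$ and $B(\mathbf n)$. So they lie in $\mathcal T$. As $\theta^0$ commutes with $X^{\mathbf r}$, the product $y^ay'^b$ is $X^{\mathbf r}$ up to a power of $q$. Hence $y=X^{\mathbf p}$, that is, $\theta^0$ commutes with $X^{\mathbf p}$. By (1.2.1), $\theta^0=1$.

The same argument applies to $\psi^{-1}X^{\mathbf p}\psi=S^{-1}B(\mathbf p)S$ and $\psi^{-1}X^{\mathbf n}\psi=S^{-1}B(\mathbf n)S$, which lie in $\mathcal T$ by Lemma 1.3. It gives $\psi^0=1$, a contradiction. ◇

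**Theorem.** *The space $A_T$ is an adapted algebra. It is a $q$-polynomial algebra on $N$ elements $z_1,\dots,z_N$ of $\mathcal B^*$, and every element of $A$ is a Laurent polynomial in the $z_j$. An element of $\mathcal B^*$ which $q$-commutes with all the $z_j$ belongs to $A_T$.*

*Proof.* Let $z_j=B(\mathbf m_j)$, where the $\mathbf m_j$ form the basis generating $C_T$. By the lemma, conjugation by $\theta$ maps the span of the $X^{\mathbf m}$, $\mathbf m\in C_T$, onto $A_T$. So $A_T$ is a $q$-polynomial algebra with property (i) of Definition 0.1. The Laurent property is Proposition 2.5 (iii). The last assertion follows from Proposition 2.5 (ii) and the lemma. It implies property (ii), because multiplicative elements $q$-commute. ◇

**4.3.** We come to the main result.

**Theorem.** *Every subset $P^*$ of $\mathcal B^*$ with property (i) of Definition 0.1 is contained in some $A_T$. The map $T\mapsto A_T$ is a bijection from the set of $\gamma$-stable maximal rigid $\Pi$-modules onto the set of adapted algebras.*

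*Proof.* First let $B(\mathbf m)$ be strongly real. By Proposition 2.4 and Theorem 3.3, there is a rational $\eta_0>0$ such that $g(\mathbf m+\eta\rho)$ admits no nonzero semistable $J$-module for rational $\eta\in(0,\eta_0]$. By Theorem 1.4, $g(\mathbf m+\eta_0\rho)$ is interior to a unique cone $K_T$. This point is $\gamma$-invariant, so $T$ is $\gamma$-stable. None of the points $g(\mathbf m+\eta\rho)$, $0<\eta\le\eta_0$, lies on the boundary of the rational cone $K_T$. Hence $g(\mathbf m)\in K_T$, and $\mathbf m\in C_T$ by Lemma 1.4.

Now let $C$ be the monoid generated by the parameters of $P^*$. The $B(\mathbf n)$, $\mathbf n\in C$, are strongly real and pairwise multiplicative. Let $\mathbf m$ be the sum of a finite subset of $C$ which spans $\mathbb QC$. Choose $T$ with $\mathbf m\in C_T$, and let $\theta$ be as in 4.2.

For each $\mathbf n\in C$, there are integers $a,b>0$ and $\mathbf n'\in C$ with $a\mathbf n+\mathbf n'=b\mathbf m$. By Proposition 2.5 (iii), $\theta^{-1}B(\mathbf n)\theta$ lies in $\mathcal T$ and divides $\theta^{-1}B(b\mathbf m)\theta=X^{b\mathbf m}$ there. So it equals its leading term $X^{\mathbf n}$. By Lemma 4.2, $\mathbf n\in C_T$. Thus $P^*\subset A_T$.

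If $P^*$ also has property (ii), this inclusion forces $P^*=A_T\cap\mathcal B^*$. So the map is surjective. It is injective because $\mathbf m(T)$, which determines $T$, is the sum of the free generators of $C_T$. ◇

## 5. Applications and examples.

**5.1.** Recall the following theorem of [21, §4], conjectured by Leclerc. In simply laced type, let $b$ be real and let $c\in\mathcal B^*$. Either $b$ and $c$ are multiplicative, or
$$bc=q^{j'}b'+q^{j''}b''+\sum_{x\ne b',b''}a_x\,x,\qquad b'\ne b'',\quad j'<j'',\tag{5.1.1}$$
where $b',b'',x\in\mathcal B^*$ and the $a_x$ involve only exponents strictly between $j'$ and $j''$. In the second case, $b$ and $c$ do not $q$-commute. Taking $c=b^n$, one sees by induction that $b$ is strongly real.

**Corollary.** *For any semisimple $\mathfrak g$ and $b\in\mathcal B^*$, the following are equivalent:*

*(i) $b$ is strongly real,*

*(ii) $b$ lies in an adapted algebra,*

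*(iii) $Z_b$ has a dense orbit.*

*In particular, Conjecture 0.2 is true.*

*Proof.* By Theorem 4.3, each of (i) and (ii) means that the parameter of $b$ lies in some $C_T$. This implies (iii). Conversely, a rigid module with $\gamma$-invariant parameter is $\gamma$-stable. So is its Bongartz completion $T$, and the parameter lies in $C_T$. ◇

**5.2. Corollary.** *Let $b,c\in\mathcal B^*$, with $b$ in an adapted algebra. Then $b$ and $c$ $q$-commute if and only if they are multiplicative.*

*Proof.* Write $b=B(\mathbf m)$ and $c=B(\mathbf n)$, and suppose that they $q$-commute. By Corollary 5.1, applied to $\mathfrak g$ and then to $\Delta$, the element $\widetilde B(\mathbf m)$ is real.

Suppose that $\widetilde B(\mathbf m)\widetilde B(\mathbf n)$ has the form (5.1.1). The product is $\gamma$-invariant, so its two extreme terms have parameters in $L$. By Theorem 1.5 (ii), the corresponding coefficients of $bc$ are $\pm q^{j'}$ and $\pm q^{j''}$. Then no $q^{-j}bc$ is bar-invariant, a contradiction.

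So $\widetilde B(\mathbf m)\widetilde B(\mathbf n)=q^j\widetilde B(\mathbf m+\mathbf n)$, and Theorem 1.5 (ii) gives $bc=\pm q^jB(\mathbf m+\mathbf n)$. The leading terms show that the sign is $+$. ◇

**5.3.** Let $\mathfrak g$ be simply laced. Let $\varphi_R\in\mathbb C[U^-]$ be the function attached to a $\Pi$-module $R$ in [14], [16], with conventions such that the $\varphi_{V_{i,r}}$ are the flag minors. For $R$ rigid, it is the dual semicanonical basis element of the component of $R$.

**Corollary.** *If $R$ is rigid, then $B(\mathbf m(R))$ specializes to $\varphi_R$ at $q=1$.*

*Proof.* Put $\mathbf m=\mathbf m(R)$. Choose $T$ maximal rigid with $R\in\mathrm{add}\,T$, and let $\theta,\psi$ and $\mathbf p=\mathbf m(T)$ be as in 4.2. By 2.1, conjugation by $\theta$ and by $\psi$ specializes at $q=1$ to automorphisms $\Theta$ and $\Psi$.

We apply the cluster character formula, [17, Theorem 4], in two clusters. In the initial one it reads $\varphi_R=X^{\mathbf m}\sum a_dY^d$. Here $a_d$ is the Euler characteristic of the variety of submodules of $\mathrm{Ext}^1_\Pi(V,R)$ with dimension vector $d$.

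The last cluster of 1.3 has indices opposite to those of $V$, so it corresponds to the shift $V[1]$. By Lemma 1.3, its variables are images of monomials under $\Theta\Psi$. Its $\hat y$-variables are the images of the inverses of the initial ones. Since $\mathrm{Ext}^1(V[1],R)=\underline{\mathrm{Hom}}(V,R)$, the formula in this cluster reads
$$(\Theta\Psi)^{-1}\varphi_R=X^{\mathbf m}\sum a'_dY^d.$$
Now $a'_d$ is the Euler characteristic of the variety of quotients of $\underline{\mathrm{Hom}}(V,R)$ with dimension vector $d$. The monomial in front is $X^{\mathbf m}$ because $\Theta\Psi$ preserves leading terms.

The modules $\underline{\mathrm{Hom}}(V,R)$ and $\mathrm{Ext}^1_\Pi(V,R)$ lie respectively in the torsion class and the torsion-free class of the silting complex of $T$. So $\langle\mathbf p,\cdot\rangle$ is positive on the nonzero quotients of the first and negative on the nonzero submodules of the second, [3, §3]. Every nonleading term of
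$$\Theta^{-1}\varphi_R=\Psi\big((\Theta\Psi)^{-1}\varphi_R\big)$$
thus satisfies both $\langle\mathbf p,d\rangle<0$ and $\langle\mathbf p,d\rangle>0$. There are none, so $\varphi_R=\Theta(X^{\mathbf m})$. By Lemma 4.2, this is the specialization of $B(\mathbf m)$. ◇

**5.4. Corollary.** *For every reduced decomposition of $w_0$, the Lusztig parameters of an adapted algebra form the monoid generated by a basis of $\mathbb Z^N$.*

*Proof.* Theorem 1.2 (i) holds for every reduced decomposition, with its own quantum torus, [32]. So, for a suitable total order on $\mathbb Z^N$, the leading exponent is a valuation on $A$ which extends the parametrization. Distinct monomials in $z_1,\dots,z_N$ give distinct basis elements. Hence the parameters of the $z_j$ are linearly independent. Every element of $A$ is a Laurent polynomial in the $z_j$, so its valuation is that of a Laurent monomial. The parameters of the $z_j$ therefore generate $\mathbb Z^N$. ◇

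**Example.** In type B$_2$, the graph $\Delta$ has type A$_3$. Its fourteen maximal rigid modules correspond to the triangulations of a hexagon, on which $\gamma$ acts as the half-turn. Six of them are $\gamma$-stable. They give the six cones of [9, 4.2].

**5.5.** Two questions are not settled here.

The first is whether every adapted algebra is generated by a cluster. In simply laced type, [14] and Corollary 5.3 show that the clusters give exactly the $A_T$ with $T$ obtained from $V$ by mutations. By Theorem 4.3, the question is therefore equivalent to the connectedness of the mutation graph of maximal rigid $\Pi$-modules.

The second concerns the types which are not simply laced. There, we do not know whether a real element is always strongly real.

## BIBLIOGRAPHY

[1] T. ADACHI, O. IYAMA and I. REITEN. *τ-tilting theory*, Compos. Math., 150, (2014).

[2] F. AMBROSINO and D. GAIOTTO. *Renormalization group flow in Schur quantization*, arXiv:2503.16685.

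[3] S. ASAI. *The wall-chamber structures of the real Grothendieck groups*, Adv. Math., 381, (2021).

[4] P. BAUMANN and J. KAMNITZER. *Preprojective algebras and MV polytopes*, Represent. Theory, 16, (2012).

[5] K. BEHREND, J. BRYAN and B. SZENDRŐI. *Motivic degree zero Donaldson-Thomas invariants*, Invent. Math., 192, (2013).

[6] A. BERENSTEIN and A. ZELEVINSKY. *String bases for quantum groups of type $A_r$*, Adv. Soviet Math., 16, Part 1, (1993).

[7] A. BIAŁYNICKI-BIRULA. *Some theorems on actions of algebraic groups*, Ann. of Math., 98, (1973).

[8] A. B. BUAN, O. IYAMA, I. REITEN and D. SMITH. *Mutation of cluster-tilting objects and potentials*, Amer. J. Math., 133, (2011).

[9] P. CALDERO. *Adapted algebras for the Berenstein-Zelevinsky conjecture*, Transform. Groups, 8, (2003).

[10] P. DESCOMBES. *Hyperbolic localization of the Donaldson-Thomas sheaf*, arXiv:2201.12215.

[11] J. DROSCHL. *Socle formulas and pole orders in type A via vanishing cycles*, arXiv:2612.02107.

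[12] J. ENGEL and M. REINEKE. *Smooth models of quiver moduli*, Math. Z., 262, (2009).

[13] D. GAIOTTO. *$K_{\mathfrak q}$-algebras*, arXiv:2609.38702.

[14] C. GEISS, B. LECLERC and J. SCHRÖER. *Rigid modules over preprojective algebras*, Invent. Math., 165, (2006).

[15] C. GEISS, B. LECLERC and J. SCHRÖER. *Auslander algebras and initial seeds for cluster algebras*, J. London Math. Soc., 75, (2007).

[16] C. GEISS, B. LECLERC and J. SCHRÖER. *Kac-Moody groups and cluster algebras*, Adv. Math., 228, (2011).

[17] C. GEISS, B. LECLERC and J. SCHRÖER. *Generic bases for cluster algebras and the Chamber Ansatz*, J. Amer. Math. Soc., 25, (2012).

[18] C. GEISS, B. LECLERC and J. SCHRÖER. *Cluster structures on quantum coordinate rings*, Selecta Math., 19, (2013).

[19] C. GEISS and J. SCHRÖER. *Extension-orthogonal components of preprojective varieties*, Trans. Amer. Math. Soc., 357, (2005).

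[20] K. GOODEARL and M. YAKIMOV. *Integral quantum cluster structures*, Duke Math. J., 170, (2021).

[21] S.-J. KANG, M. KASHIWARA, M. KIM and S.-J. OH. *Monoidal categorification of cluster algebras*, J. Amer. Math. Soc., 31, (2018).

[22] M. KASHIWARA and M. KIM. *Laurent phenomenon and simple modules of quiver Hecke algebras*, Compos. Math., 155, (2019).

[23] M. KASHIWARA and P. SCHAPIRA. *Sheaves on manifolds*, Springer, (1990).

[24] B. KELLER. *On cluster theory and quantum dilogarithm identities*, Representations of algebras and related topics, Eur. Math. Soc., (2011).

[25] M. KONTSEVICH and Y. SOIBELMAN. *Cohomological Hall algebra, exponential Hodge structures and motivic Donaldson-Thomas invariants*, Commun. Number Theory Phys., 5, (2011).

[26] E. LAPID and A. MÍNGUEZ. *Geometric conditions for □-irreducibility of certain representations of the general linear group over a non-archimedean local field*, Adv. Math., 339, (2018).

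[27] E. LAPID and A. MÍNGUEZ. *Socle formulas for rigid irreducible components of Lusztig's nilpotent varieties in type A*, arXiv:2610.26764.

[28] B. LECLERC. *Imaginary vectors in the dual canonical basis of $U_q(\mathfrak n)$*, Transform. Groups, 8, (2003).

[29] G. LUSZTIG. *Introduction to quantum groups*, Progress in Math., 110, Birkhäuser, (1993).

[30] P. McNAMARA. *Cluster monomials are dual canonical*, arXiv:2112.04109.

[31] F. QIN. *Triangular bases in quantum cluster algebras and monoidal categorification conjectures*, Duke Math. J., 166, (2017).

[32] F. QIN. *Dual canonical bases and quantum cluster algebras*, arXiv:2003.13674; see also the notes arXiv:2307.08455.

[33] M. REINEKE. *The Harder-Narasimhan system in quantum groups and cohomology of quiver moduli*, Invent. Math., 152, (2003).

[34] T. RICHARZ. *Spaces with $\mathbb G_m$-action, hyperbolic localization and nearby cycles*, J. Algebraic Geom., 28, (2019).

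[35] C. M. RINGEL. *PBW-bases of quantum groups*, J. Reine Angew. Math., 470, (1996).

[36] H. SAKAMOTO. *Monoidal analog of cluster-tilting theory and monoidal reachability of acyclic cluster algebras*, arXiv:2611.34918.

Keywords: dual canonical basis, preprojective algebras, quantum cluster algebras.
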